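\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\bb}{\mathbb}
\newcommand{\ovl}{\overline}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Alt}{\mathfrak{A}}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{On the Galois Groups of Periodic Points for Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be the function field of a complex curve of gonality $\gamma$ and $f \in K[z]$ a non-isotrivial polynomial of degree $d \geq 2$. We show that the Galois group of any point of period $n \geq e^{c_1\gamma}$ has an alternating composition factor of degree at least $\max\{5, (\log n)/c_1\}$, where $c_1$ depends only on $d$. Hence the length of a $K$-rational cycle and the number of periodic points solvable by radicals are bounded in terms of $d$ and $\gamma$. We also bound the number of preperiodic points in the maximal abelian extension of $K$ in terms of $d$ and $\gamma$. These are dynamical analogues, over function fields, of Mazur's isogeny theorem and of a weak form of Serre's uniformity question. They extend a theorem of Doyle--Poonen \cite{DP20} from $z^d+c$ to all polynomials. The proof compares a lower bound for ramification, given by an interpolation determinant, with an upper bound for the number of places at which cycles collide.
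\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be the function field of a smooth projective curve over $\bb{C}$, and let $\gamma$ be its gonality, the least value of $[K:\bb{C}(t)]$ for $t \in K$. Let $f \in K[z]$ have degree $d \geq 2$ and be non-isotrivial, meaning that it is not conjugate over $\ovl{K}$ to an element of $\bb{C}[z]$. For $f = z^d + c$, Doyle--Poonen \cite{DP20} prove that
\begin{equation} \label{eq: IntroUBC}
\# \{ x \in K \mid x \text{ is preperiodic for } f\} \leq B(d,\gamma).
\end{equation}
This is a function field case of the conjecture of Morton--Silverman \cite{MS94}, which is modelled on the boundedness of torsion on elliptic curves.

For elliptic curves one asks for more than a bound on rational torsion. Mazur \cite{Maz78} bounds Galois-stable cyclic subgroups, and Serre \cite{Ser72} asks whether the Galois groups of torsion points are large, uniformly in the curve. The dynamical counterparts are to bound the length of a $K$-rational cycle, that is, a cycle stable under $\Gal(\ovl{K}/K)$, and to show that the Galois groups of periodic points are large, uniformly in $f$. Neither follows from \eqref{eq: IntroUBC}, since the points of a rational $n$-cycle can have degree $n$. We treat both problems for all polynomials. By the Galois group of $x \in \ovl{K}$ we mean that of the normal closure of $K(x)/K$. Periods are always exact periods, and $\Alt_m$ is the alternating group of degree $m$.

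\begin{theorem} \label{IntroPeriodic}
For each $d \geq 2$ there is a constant $c_1 > 0$ with the following property. Let $K$ be a complex function field of gonality $\gamma$ and $f \in K[z]$ a non-isotrivial polynomial of degree $d$. If $x \in \ovl{K}$ has period $n \geq e^{c_1 \gamma}$, then the Galois group of $x$ has a composition factor $\Alt_m$ with
$$m \geq \max\left\{5, \frac{\log n}{c_1}\right\}.$$
In particular, every periodic point solvable by radicals over $K$ has period less than $e^{c_1\gamma}$.
\end{theorem}

A quadratic polynomial has infinitely many preperiodic points that are solvable by radicals, namely the iterated preimages of its fixed points. Over the maximal abelian extension $K^{\ab}$, however, we can bound all preperiodic points.

\begin{theorem} \label{IntroAbelian}
Let $K$ and $f$ be as in Theorem \ref{IntroPeriodic}. There is a constant $c_2$, depending only on $d$ and $\gamma$, such that
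$$\# \{ x \in K^{\ab} \mid x \text{ is preperiodic for } f\} \leq c_2.$$
\end{theorem}

Both constants are effective. Theorem \ref{IntroPeriodic} gives the analogue of the isogeny theorem, together with a consequence over number fields in which the threshold does not depend on the family.

\begin{corollary} \label{IntroCycles}
Let $c_1 = c_1(d)$ be as above.
\begin{enumerate}
\item If a non-isotrivial $f \in K[z]$ of degree $d$ has a $K$-rational $n$-cycle, then $\gamma > (\log n)/c_1$.
\item Let $(f_t)$ be a non-isotrivial family of degree $d$ polynomials parametrized by a geometrically irreducible curve over a number field $k$, and let $\delta \geq 1$. For each $n \geq e^{2c_1\delta}$, only finitely many pairs $(t,C)$, with $C$ an $n$-cycle of $f_t$, are defined over an extension of $k$ of degree at most $\delta$.
\end{enumerate}
\end{corollary}

For $z^d + c$ over $\bb{C}(c)$, the Galois groups of periodic points are full wreath products by Bousch \cite{Bou92}, Lau--Schleicher \cite{LS94} and Morton \cite{Mor98}. Doyle--Poonen \cite{DP20} show that the curves parametrizing $n$-cycles in this family have gonality tending to infinity. Further families satisfying \eqref{eq: IntroUBC} were found by Doyle--Faber \cite{DF24}. Looper \cite{Loo21} deduced uniform boundedness of $K$-rational preperiodic points for all polynomials from a consequence of Vojta's conjecture, a proof of which has been announced in \cite{OAI26}. For abelian varieties over function fields, see Looper--Yap \cite{LY26}. Preperiodic points in cyclotomic and abelian extensions were studied for a fixed map over a number field by Dvornicich--Zannier \cite{DZ07} and Ferraguti--Pagano \cite{FP26}. We use none of these results.

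We do not obtain a full open image theorem: for $z^d+c$ the true value of $m$ is about $d^n/n$. Our method also leaves open the case of rational maps, where an exception is needed. Indeed, the images of $3$-power torsion points under a Latt\`es quotient are periodic for the doubling map and are solvable by radicals.

The proofs compare two estimates for the ramification of a preperiodic point. Suppose that $f$ is monic and centered. Let $h(f)$ be its height, $S$ its set of bad places and $g$ the genus of $K$. For $x \in \ovl{K}$, let $\rho(x)$ be the sum over $v \notin S$ of the proportion of conjugates of $x$ that are moved by inertia at $v$. Precise definitions are in Section \ref{sec: Heights}.

\begin{theorem} \label{IntroRamification}
Let $f \in K[z]$ be monic and centered of degree $d \geq 2$ with $h(f) > 0$. If $x \in \ovl{K}$ is preperiodic and its forward orbit has $N$ elements, then
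$$h(f) \log_d N \leq 12 \bigl(\rho(x) + g + d\, h(f)\bigr).$$
\end{theorem}

To prove this, we attach to each point $x$ of the orbit its jet $(x, dx/dt)$, as Manin \cite{Man63} and Buium \cite{Bui92} do for abelian varieties. At a bad place, preperiodic points cluster in small discs, a fact which Benedetto \cite{Ben07} combines with the product formula. Over a function field their derivatives cluster as well. An interpolation determinant in the jets, of the kind used by Bombieri--Pila \cite{BP89} and Heath-Brown \cite{HB02}, is therefore very small at every bad place. At good places it can only be large because of ramification.

For the upper bound, let $x$ have period $n$. As in \cite{Bou92, LS94}, inertia at a good place comes from parabolic cycles of the reduction, so it moves a bounded number of $n$-cycles. We show that a given cycle is rotated at $O_d(\omega(n) h(f))$ places, where $\omega(n)$ is the number of primes dividing $n$. Away from those places, it is sent to another given cycle at $O_d(h(f))$ places. Since $\omega(n) = o(\log n)$, Theorem \ref{IntroRamification} forces inertia to connect our cycle to many others. A theorem of Jordan on permutations of small support then produces the alternating group.

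\section{Heights and Ramification} \label{sec: Heights}
\subsection{Places of Function Fields}
Let $L/K$ be a finite Galois extension and $w$ a place of $L$ above a place $v$ of $K$. We normalize $\ord_w$ so that it extends $\ord_v: K^{\times} \twoheadrightarrow \bb{Z}$, and put $|\cdot|_w = e^{-\ord_w}$. Let $N_w$ be the reciprocal of the number of places of $L$ above $v$. Then
$$\sum_w N_w \log |u|_w = 0 \quad \text{for all } u \in L^{\times}.$$
For a set $T$ of places of $L$, we write $\|T\| = \sum_{w \in T} N_w$.

If $\pi \in K$ is a uniformizer at $v$, then $L_w = \bb{C}((\pi^{1/e}))$ for some integer $e$. The inertia group $I_w \subseteq \Gal(L/K)$ is cyclic and acts trivially on the residue field $\bb{C}$. If $u \in L^{\times}$ is fixed by a subgroup of index $j$ in $I_w$, then
\begin{equation} \label{eq: Denominator}
\ord_w(u) \in \tfrac{1}{j}\bb{Z}.
\end{equation}

\subsection{Monic Centered Polynomials}
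Let $f = z^d + a_2 z^{d-2} + \cdots + a_d \in K[z]$. We set
$$r_v = \max\left\{0, \max_{j} \frac{1}{j} \log |a_j|_v\right\}, \qquad h(f) = \sum_v r_v, \qquad S = \{v \mid r_v > 0\}.$$
Places in or above $S$ are called bad, and all others good. We have $h(f) > 0$ exactly when some $a_j$ is non-constant. As $r_v \geq 1/d$ on $S$, we also have $|S| \leq d\,h(f)$. If $|z|_w > e^{r_v}$ then $|f(z)|_w = |z|_w^d$, so every preperiodic point satisfies $\log|x|_w \leq r_v$.

\begin{proposition} \label{ZeroCount}
Let $u \in L^{\times}$ be a polynomial expression in preperiodic points of $f$, with coefficients in $\bb{C}$ and total degree at most $k$. Then $\ord_w(u) \geq 0$ at every good place and
$$\sum_{w \text{ good}} N_w \ord_w(u) \leq k\, h(f).$$
\end{proposition}

\begin{proof}
We have $\log |u|_w \leq k r_v$ at every place. Apply the product formula.
\end{proof}

For $x \in L$, we define
$$\rho(x) = \bigl\| \{ w \text{ good} \mid I_w \text{ does not fix } x\} \bigr\|.$$
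This agrees with the description in the introduction, and so it does not depend on $L$. Clearly $\rho(f(x)) \leq \rho(x)$.

The next proposition lets us pass from gonality to genus. An inequality of Castelnuovo--Severi type plays a similar role in \cite{DP20}.

\begin{proposition} \label{SmallGenus}
Let $K$ have gonality $\gamma$ and let $f \in K[z]$ be non-isotrivial of degree $d$. There are function fields $K_0, M \subset \ovl{K}$ and an affine map $\varphi \in M[z]$ such that:
\begin{enumerate}
\item $M$ is Galois of degree at most $(d\gamma)!$ over each of $K$ and $K_0$;
\item $f_0 = \varphi \circ f \circ \varphi^{-1}$ is monic, centered and defined over $K_0$;
\item the height of $f_0$ over $K_0$ is positive, and the genus of $K_0$ is at most $d^2 \gamma\, h(f_0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $t$ with $[K:\bb{C}(t)] = \gamma$. Adjoining a $(d-1)$-th root of the leading coefficient of $f$ gives a field $K'$ over which $f$ is affinely conjugate to some $f_0 = z^d + a_2z^{d-2} + \cdots + a_d$. Not all $a_j$ are constant. Let $K_0 = \bb{C}(t,a_2,\ldots,a_d)$ and let $M$ be the normal closure of $K'/\bb{C}(t)$. Since $[K':\bb{C}(t)] \leq d\gamma$, we get (1) and (2).

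A general $\bb{C}$-linear combination $u$ of the $a_j$ is non-constant and satisfies $K_0 = \bb{C}(t,u)$. It has at most $d\,h(f_0)$ poles counted with multiplicity. By Riemann's inequality \cite[Corollary 3.11.4]{Sti09}, the genus of $K_0$ is at most
$$([K_0:\bb{C}(t)]-1)([K_0:\bb{C}(u)]-1) \leq d\gamma \cdot d\,h(f_0). \qedhere$$
\end{proof}

In Sections \ref{sec: Bad}--\ref{sec: Good}, the polynomial $f \in K[z]$ is monic and centered with $h = h(f) > 0$. The field $L$ is a finite Galois extension of $K$ containing the preperiodic points under discussion.

\section{Discs at Places of Bad Reduction} \label{sec: Bad}
Fix a bad place $w \mid v$ and let $\bb{C}_w$ be the completion of an algebraic closure of $L_w$. Write $r = r_v$, $R = e^r$ and $\bb{D} = \{z \in \bb{C}_w \mid |z| \leq R\}$. Then $f^{-1}(\bb{D}) \subseteq \bb{D}$.

\begin{proposition} \label{TopLevel}
For $c \in \bb{D}$, a disc of radius less than $R$ contains at most $d-1$ roots of $f - c$, counted with multiplicity. Moreover, $f$ has a critical point $\alpha$ with $|f^i(\alpha)| = R^{d^i}$ for all $i \geq 1$.
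\end{proposition}

\begin{proof}
Take $\lambda$ with $|\lambda| = R$. The polynomial $\lambda^{-d}(f(\lambda z) - c)$ has integral coefficients. Its reduction $P$ does not depend on $c$, and it is monic, centered and different from $z^d$. As the residue characteristic is $0$, it has at least two distinct roots. This gives the first claim.

It also follows that some root of $P'$ is not a root of $P$. Lifting this root gives a critical point $\alpha$ of $f$ with $|f(\alpha)| = R^d > R$, and the second claim follows.
\end{proof}

Now fix $k \geq 1$ and put $F = f^k$ and $D = d^k$. The residue field is infinite, so we may choose $c \in \bb{D}$ such that
$$|F(\beta) - c| = \max\{R, |F(\beta)|\} \quad \text{for every critical point } \beta \text{ of } F.$$
Let $z_1,\ldots,z_D \in \bb{D}$ be the roots of $F - c$. For $s \geq 0$, let $B_s(z)$ be the closed disc of radius $Re^{-s}$ about $z$. For $z \in F^{-1}(\bb{D})$, consider
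$$\psi_z(s) = \log \sup_{B_s(z)} |F - c| = \sum_{j=1}^{D} \log \max\{|z - z_j|, Re^{-s}\}.$$
This function is continuous and piecewise linear, with slope $-\#\{j \mid z_j \in B_s(z)\}$. It equals $Dr$ at $s = 0$ and is at most $r$ for large $s$. Let $\tau(z) > 0$ be the least $s$ with $\psi_z(s) = r$. Then $B_s(z) \subseteq F^{-1}(\bb{D})$ if and only if $s \geq \tau(z)$.

For a disc $B \subseteq \bb{D}$, put $a(B) = 0$ if $B \subseteq F^{-1}(\bb{D})$, and $a(B) = \#\{j \mid z_j \in B\}$ otherwise. Integrating the slope of $\psi_z$ gives
\begin{equation} \label{eq: Capacity}
\int_0^{\infty} a(B_s(z))\, ds = \int_0^{\tau(z)} a(B_s(z))\, ds = (D-1) r \quad \text{for all } z \in F^{-1}(\bb{D}).
\end{equation}

\begin{proposition} \label{Depth}
We have $\sum_{j=1}^{D} \tau(z_j) \geq kDr$.
\end{proposition}

\begin{proof}
On the disc of radius $Re^{-\tau(z_j)}$ about $z_j$ we have $|F - c| \leq R$. Cauchy's estimate gives $\log |F'(z_j)| \leq \tau(z_j)$. Computing the resultant of $F - c$ and $F'$ in two ways, we obtain
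$$\sum_j \tau(z_j) \geq \sum_j \log |F'(z_j)| = \sum_{F'(\beta) = 0} \log \max\{R, |F(\beta)|\},$$
where roots are counted with multiplicity. Every term on the right is positive. Since $F' = \prod_{i=0}^{k-1} f' \circ f^i$, for each $0 \leq i < k$ the roots of $F'$ include the $d^i$ solutions of $f^i(\beta) = \alpha$. By Proposition \ref{TopLevel}, each of these contributes $d^{k-i}r$.
\end{proof}

We will also need to separate two preperiodic points by a polynomial of bounded degree that behaves like an indicator function.

\begin{proposition} \label{Separation}
Let $x \neq y$ be preperiodic points in $L$. There are a bad place $w$ and $E \in \bb{C}_w[z]$ of degree less than $d^2$ such that the value of $E$ at every preperiodic point reduces to $0$ or $1$, with $E(x)$ reducing to $1$ and $E(y)$ to $0$.
\end{proposition}

\begin{proof}
Take $k = 2$ at each bad place. By Proposition \ref{TopLevel}, we have $a(B_s(x)) \leq d(d-1)$ for $s > 0$. Then \eqref{eq: Capacity} gives $\tau(x) > r$, so the disc $B = B_{\tau(x)}(x)$ has radius $\delta < 1$. We know that $|x-y|_w \leq 1$ at good places and that $S$ is non-empty. By the product formula, there is a bad place $w$ at which $y \notin B$. We work at this place.

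Write $F - c = F_1F_2$ with $F_1 = \prod_{z_j \in B}(z - z_j)$, and let $a = \deg F_1$. We have $a \geq 1$ because $\psi_x$ is strictly decreasing just before $\tau(x)$. The equality $\psi_x(\tau(x)) = r$ says that $\delta^a |F_2(x)| = R$.

Put $E = F_2/F_2(x)$. As $F_2$ has no root in $B$, we have $|E - 1| < 1$ on $B$. If $z \in F^{-1}(\bb{D}) \setminus B$, then $|F_1(z)| > \delta^a$ and $|F_1(z)F_2(z)| \leq R$, so that $|E(z)| < 1$. All preperiodic points lie in $F^{-1}(\bb{D})$, which finishes the proof.
\end{proof}

\section{Interpolation Determinants} \label{sec: Determinants}
\subsection{The Local Estimate}
We keep a bad place $w$ fixed. For $\nu \geq 0$, let $\kappa(\nu)$ be the least possible sum of the total degrees of $\nu$ distinct monomials $X^pY^q$ with $q \leq 2$. For all integers $a,\nu \geq 0$, we have
\begin{equation} \label{eq: Kappa}
\kappa(\nu) \geq a\nu - \tfrac{3}{2}a^2 + \tfrac{1}{2}a.
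\end{equation}
This is clear if $a = 0$. If $a \geq 1$, then $a\nu - \kappa(\nu)$ is at most the sum of $a - p - q$ over all such monomials with $p + q < a$. That sum equals
$$\frac{a(a+1)}{2} + \frac{a(a-1)}{2} + \frac{(a-1)(a-2)}{2} = \frac{3a^2 - 3a + 2}{2} \leq \frac{3a^2 - a}{2}.$$

\begin{proposition} \label{Cluster}
Let $(x_i,y_i)$, $1 \leq i \leq \nu$, be points of the closed unit bidisc in $\bb{C}_w^2$ such that the $x_i$ are distinct and $|y_i - y_j| \leq |x_i - x_j|$. Let $P_1,\ldots,P_{\nu} \in \bb{C}_w[X,Y]$ have integral coefficients and degree at most $2$ in $Y$. Then
$$-\log |\det (P_j(x_i,y_i))| \geq \int_0^{\infty} \sum_{B} \kappa(\nu(B))\, ds,$$
where $B$ runs over the closed discs of radius $e^{-s}$ and $\nu(B) = \#\{i \mid x_i \in B\}$.
\end{proposition}

\begin{proof}
We use induction on $\nu$. The case $\nu = 1$ holds as $\kappa(0) = \kappa(1) = 0$. For $\nu \geq 2$, choose $\lambda$ with $|\lambda| = \max |x_i - x_j| = e^{-s_0}$, and write $(x_i,y_i) = (x_1,y_1) + \lambda(x_i^*,y_i^*)$. The points $(x_i^*,y_i^*)$ satisfy the same hypotheses.

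The coefficient of $X^pY^q$ in $P_j(x_1 + \lambda X, y_1 + \lambda Y)$ has absolute value at most $|\lambda|^{p+q}$. By multilinearity, our determinant is a linear combination of determinants of $\nu$ distinct monomials evaluated at the $(x_i^*,y_i^*)$, with coefficients of absolute value at most $e^{-s_0\kappa(\nu)}$. This accounts for the integral over $[0,s_0]$.

The $x_i^*$ lie in at least two residue classes. Group the rows of each new determinant by residue class and take the Laplace expansion. The induction hypothesis applies to each minor in it. Adding the resulting bounds over the residue classes gives the integral over $(s_0,\infty)$.
\end{proof}

Let $D = d^k$ with $k \geq 1$, and let $x_1,\ldots,x_{3D} \in L$ be distinct preperiodic points. For a derivation $\partial$ of $L$, we set
$$\Delta_{\partial} = \det \bigl( x_i^p (\partial x_i)^q \bigr)_{1 \leq i \leq 3D,\ 0 \leq p < D,\ 0 \leq q \leq 2}.$$
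For $u \in K$ we have $\Delta_{u\partial} = u^{3D}\Delta_{\partial}$.

\begin{proposition} \label{BadEstimate}
Let $\pi$ be a uniformizer at a bad place $v$ and let $\theta = \pi\, d/d\pi$. Then for $w \mid v$,
$$\log |\Delta_{\theta}|_w \leq \left(3 - \frac{k}{2}\right) D r_v.$$
\end{proposition}

\begin{proof}
On $L_w = \bb{C}((\pi^{1/e}))$ we have $|\theta u| \leq |u|$. So if $|\lambda| = R$, Proposition \ref{Cluster} applies to the points $\lambda^{-1}(x_i, \theta x_i)$. The total degrees of our $3D$ monomials add up to $\frac{3}{2}D(D-1) + 3D$. Hence
$$\log |\Delta_{\theta}| \leq \left(\tfrac{3}{2}D(D-1) + 3D\right) r - \int_0^{\infty} \sum_B \kappa(\nu(B))\, ds,$$
where $B$ now runs over the discs of radius $Re^{-s}$ in $\bb{D}$. Summing \eqref{eq: Capacity} over the $x_i$, and then over the $z_j$, gives
$$\int_0^{\infty} \sum_B a(B)\nu(B)\, ds = 3D(D-1)r, \qquad \int_0^{\infty} \sum_B a(B)^2\, ds = D(D-1)r.$$
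By Proposition \ref{Depth},
$$\int_0^{\infty} \sum_B a(B)\, ds = \sum_j \tau(z_j) \geq kDr.$$
Applying \eqref{eq: Kappa} with $a = a(B)$, we find that the integral of $\sum_B \kappa(\nu(B))$ is at least $\frac{3}{2}D(D-1)r + \frac{1}{2}kDr$. The claim follows.
\end{proof}

\subsection{Non-Vanishing}
Fix a non-constant $t \in K$ and write $\dot{x} = dx/dt$. Let $\dot{f}$ be obtained from $f$ by differentiating its coefficients. Then $\dot{f} \neq 0$ and $\deg \dot{f} \leq d-2$.

\begin{proposition} \label{NonVanishing}
Let $\mathcal{P} \subset L$ be a finite set with $f(\mathcal{P}) \subseteq \mathcal{P}$ and $|\mathcal{P}| > 5d^2D$. Then $\Delta_{d/dt} \neq 0$ for some $x_1,\ldots,x_{3D} \in \mathcal{P}$.
\end{proposition}

\begin{proof}
We first show that no $U \in L(X)$ satisfies
\begin{equation} \label{eq: Invariant}
U \circ f = f' U + \dot{f}.
\end{equation}
If $U$ has $p$ finite poles counted with multiplicity, then the left side has $dp$ and the right side has at most $p$. So $U$ is a polynomial. If its degree were $q \geq 2$, the two sides would have the different degrees $dq$ and $d-1+q$. Thus $U = \alpha X + \beta$. Comparing the coefficients of $X^d$ and then of $X^{d-1}$ gives $\alpha = \beta = 0$. Then $\dot{f} = 0$, which is false.

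Suppose that all the determinants vanish. Then some non-zero $A = A_2(X)Y^2 + A_1(X)Y + A_0(X)$, with $\deg A_i < D$, vanishes on $J = \{(x,\dot{x}) \mid x \in \mathcal{P}\}$. By the chain rule, $J$ is mapped into itself by
$$\Phi(X,Y) = \bigl(f(X), f'(X)Y + \dot{f}(X)\bigr).$$
So $\tilde{A} = A \circ \Phi = \tilde{A}_2Y^2 + \tilde{A}_1Y + \tilde{A}_0$ also vanishes on $J$, and $\deg \tilde{A}_i \leq 2dD$.

If $A_2 \neq 0$, then $\tilde{A}_2A - A_2\tilde{A}$ is non-zero. Otherwise $\tilde{A}_1/\tilde{A}_2 = A_1/A_2$, which is \eqref{eq: Invariant} for $U = -A_1/(2A_2)$. Hence in all cases there is a non-zero $Q = Q_1(X)Y + Q_0(X)$ vanishing on $J$, with $\deg Q_i \leq 3dD$. We have $Q_1 \neq 0$ since $|\mathcal{P}| > 3dD$.

Eliminating $Y$ between $Q$ and $Q \circ \Phi$ shows that
$$Q_1 \cdot \bigl(Q_0 \circ f + \dot{f} \cdot (Q_1 \circ f)\bigr) - Q_0 \cdot f' \cdot (Q_1 \circ f)$$
vanishes on $\mathcal{P}$. Its degree is at most $3d(d+1)D + d \leq 5d^2D$, so it is zero. This is \eqref{eq: Invariant} for $U = -Q_0/Q_1$, a contradiction.
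\end{proof}

\begin{proof}[Proof of Theorem \ref{IntroRamification}]
Let $k$ be the largest integer with $5d^{k+2} < N$, so that $\log_d N \leq k+6$. We may assume $k \geq 1$. By Proposition \ref{NonVanishing}, the forward orbit of $x$ contains points $x_1,\ldots,x_{3D}$ with $\Delta = \Delta_{d/dt} \neq 0$, where $D = d^k$. If $\pi$ is a uniformizer at $v$ and $w \mid v$, then
$$\log |\Delta|_w = \log |\Delta_{d/d\pi}|_w + 3D \ord_v(dt).$$
At a bad place, Proposition \ref{BadEstimate} gives
$$\log |\Delta_{d/d\pi}|_w \leq 3D + (3 - k/2)Dr_v.$$
At a good place the $x_i$ are integral, so $\ord_w(dx_i/d\pi) \geq -1$. If $I_w$ fixes $x_i$, then $x_i \in \bb{C}[[\pi]]$ and $\ord_w(dx_i/d\pi) \geq 0$. Therefore
$$\log |\Delta_{d/d\pi}|_w \leq 2\, \#\{i \mid I_w \text{ does not fix } x_i\}.$$
We now apply the product formula to $\Delta$. Since $\rho(x_i) \leq \rho(x)$, we get
$$0 \leq 3D(2g-2) + 3D|S| + (3 - k/2)Dh + 6D\rho(x).$$
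As $|S| \leq dh$, this gives $(k+6)h \leq 12\rho(x) + 12g + (6d+12)h$, and $6d + 12 \leq 12d$.
\end{proof}

\section{Inertia at Places of Good Reduction} \label{sec: Good}
We write an $n$-cycle as $C = (x_i)_{i \in \bb{Z}/n}$ with $f(x_i) = x_{i+1}$. A Galois automorphism that preserves $C$ acts on it by a shift of indices. At a good place $w$, the reduction $\ovl{f}$ is a complex polynomial of degree $d$.

We recall some facts about parabolic cycles \cite[\S 10]{Mil06}. Let $z_0$ have period $p$ under $\ovl{f}$, with multiplier a primitive $q$-th root of unity. There is an integer $\nu \geq 1$ such that, for every multiple $n$ of $pq$, each point of the cycle is a root of $\ovl{f}^{\,n}(z) - z$ of multiplicity $\nu q + 1$. The cycle attracts at least $\nu$ finite critical points. So the sum of the numbers $\nu$ over all parabolic cycles is at most $d-1$.

\begin{proposition} \label{SmallSupport}
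For a good place $w$ and any $n$, the group $I_w$ moves at most $2d-2$ cycles of period $n$.
\end{proposition}

\begin{proof}
If $\sigma \in I_w$ and $\sigma C \neq C$, then $x_0$ and $\sigma x_0$ are distinct roots of $f^n(z) - z$ with the same reduction. So $C$ reduces to a parabolic cycle with $pq \mid n$. At most $p(\nu q + 1) \leq 2\nu n$ roots of $f^n(z) - z$ reduce to points of this cycle. Hence at most $2\nu$ cycles of period $n$ reduce to it. Now sum over the parabolic cycles.
\end{proof}

In particular, the stabilizer $I_{w,C}$ of $C$ in $I_w$ has index at most $2d$. Let $T(C)$ be the set of good places $w$ such that $I_{w,C}$ acts non-trivially on $C$. At such a place the points of $C$ may collide only to order $1/n$. To count these places, we therefore need an invariant of the whole cycle.

\begin{proposition} \label{Rotation}
For an $n$-cycle $C$, we have $\|T(C)\| \leq 4d^3 \omega(n) h$.
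\end{proposition}

\begin{proof}
Let $\ell$ be a prime dividing $n$ and put $q = n/\ell$. Let $E$ be the polynomial given by Proposition \ref{Separation} for $x_0$ and $x_q$. The sum $\sum_i (E(x_i) - E(x_{i+q}))^2$ reduces to a positive integer, so it is non-zero. Expanding it, we find $a,b < d^2$ such that
$$u_{\ell} = \sum_{i \in \bb{Z}/n} (x_i^a - x_{i+q}^a)(x_i^b - x_{i+q}^b) \neq 0.$$
This element is invariant under shifts, so it is fixed by $I_{w,C}$ for every good $w$.

Let $w \in T(C)$. Then $I_{w,C}$ acts through a non-trivial subgroup of $\bb{Z}/n$, which contains $n/\ell$ for some prime $\ell \mid n$. For this $\ell$, the points $x_i$ and $x_{i+n/\ell}$ have the same reduction for all $i$. Thus $\ord_w(u_{\ell}) > 0$, and \eqref{eq: Denominator} gives $\ord_w(u_{\ell}) \geq 1/(2d)$. By Proposition \ref{ZeroCount}, each $\ell$ accounts for a set of places of weight at most $2d \cdot 2d^2h$.
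\end{proof}

For distinct $n$-cycles $C$ and $C'$, let $Z(C,C')$ be the set of good places $w \notin T(C)$ such that $\sigma C = C'$ for some $\sigma \in I_w$. At such a place the two cycles are congruent after a shift. The difficulty is that the shift depends on $w$.

\begin{proposition} \label{Collision}
We have $\|Z(C,C')\| \leq 4d^2h$.
\end{proposition}

\begin{proof}
Write $Z = Z(C,C')$, $C = (x_i)$ and $C' = (y_i)$. For $w \in Z$, the group $I_{w,C}$ fixes $C$ pointwise. It also fixes $C'$ pointwise, because $I_w$ is abelian. By \eqref{eq: Denominator} and Proposition \ref{ZeroCount}, it is enough to find a non-zero $u \in L$ which vanishes at every $w \in Z$ and is a polynomial over $\bb{C}$ of degree at most $2d$ in the $x_i$ and $y_i$.

Let $\zeta \in \bb{C}$ be a primitive $n$-th root of unity, and write
$$x_i = \sum_{k \in \bb{Z}/n} \xi_k \zeta^{ik}, \qquad y_i = \sum_{k \in \bb{Z}/n} \eta_k \zeta^{ik}.$$
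The $\xi_k$ and $\eta_k$ are $\bb{C}$-linear in the points of the cycles. For each $w \in Z$, there is an integer $a_w$ such that
\begin{equation} \label{eq: Shift}
\eta_k \equiv \zeta^{a_wk} \xi_k \pmod{w} \quad \text{for all } k.
\end{equation}
If for some $k$ exactly one of $\xi_k,\eta_k$ is non-zero, we take that one as $u$. So we may assume that $(\xi_k)$ and $(\eta_k)$ have the same support $A$. Put $\theta_k = \eta_k/\xi_k$ for $k \in A$.

Let $\mathcal{T} \subseteq (\ovl{K}^{\times})^A$ be the group of all $(\lambda_k)$ such that
$$\lambda_{k_1} \cdots \lambda_{k_p} = \lambda_{l_1} \cdots \lambda_{l_q} \quad \text{whenever} \quad k_1 + \cdots + k_p = l_1 + \cdots + l_q \text{ in } \bb{Z}/n,$$
where $0 \leq p,q \leq d$ and all indices lie in $A$. If $(\theta_k)$ violates one of these relations, then by \eqref{eq: Shift} we may take
$$u = \prod_i \eta_{k_i} \prod_j \xi_{l_j} - \prod_i \xi_{k_i} \prod_j \eta_{l_j}.$$
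So we may assume that $(\theta_k) \in \mathcal{T}$.

We claim that $\mathcal{T}$ is finite. Given $(\lambda_k) \in \mathcal{T}$, put $z_i = \sum_{k \in A} \lambda_k \xi_k \zeta^{ik}$. The $l$-th Fourier coefficient of $f(z_i) - z_{i+1}$ is a sum of terms indexed by tuples in $A$ of length at most $d$ with sum $l$. The product of the $\lambda_k$ is the same for all of these tuples. Hence this coefficient is a multiple of the $l$-th Fourier coefficient of $f(x_i) - x_{i+1}$, which is zero. Thus $f(z_i) = z_{i+1}$ for all $i$. There are only finitely many such sequences, and $(z_i)$ determines $(\lambda_k)$. This proves the claim. It follows that every $\theta_k$ is a root of unity, and in particular a constant.

For $k \in A$, the set $H_k = \{a \in \bb{Z} \mid \zeta^{ak} = \theta_k\}$ is either empty or a residue class. An integer $a$ lying in every $H_k$ would give $y_i = x_{i+a}$, contrary to $C \neq C'$. By the Chinese remainder theorem, finitely many residue classes that meet pairwise have a common element. So there are $k,l \in A$, possibly equal, with $H_k \cap H_l = \emptyset$. If $\xi_k\xi_l$ were a unit at some $w \in Z$, then \eqref{eq: Shift} would give $a_w \in H_k \cap H_l$. We may therefore take $u = \xi_k\xi_l$.
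\end{proof}

\section{Proofs of Theorems \ref{IntroPeriodic} and \ref{IntroAbelian}}
Let $K$ and $f$ be as in the introduction, and take $K_0, M, \varphi, f_0$ from Proposition \ref{SmallGenus}. We apply the preceding sections to $f_0$ over $K_0$, so that $h = h(f_0)$ and $g \leq d^2\gamma h$.

We use the following theorem of Jordan \cite[\S 3.3]{DM96}. For each $s$ there is an effective constant $J(s)$ such that a primitive permutation group of degree $m > J(s)$ contains $\Alt_m$ as soon as it has a non-identity element moving at most $s$ points.

\begin{proof}[Proof of Theorem \ref{IntroPeriodic}]
Let $C$ be the cycle of $\varphi(x)$ under $f_0$, and let $L$ be the normal closure of $K_0(\varphi(x))/K_0$. The groups $I_w$ for good $w$ generate a normal subgroup of $\Gal(L/K_0)$. Let $\Gamma$ be its preimage in $\Gal(\ovl{K}/K_0)$, and let $b$ be the number of cycles in the orbit $\Gamma C$.

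If $w$ is good and $I_w$ does not fix $\varphi(x)$, then $w$ lies in $T(C)$ or in $Z(C,C')$ for some $C' \in \Gamma C$. Propositions \ref{Rotation} and \ref{Collision} give $\rho(\varphi(x)) \leq 4d^3(\omega(n) + b)h$. By Theorem \ref{IntroRamification},
$$\log_d n \leq 48d^3(\omega(n) + b) + 12d^2\gamma + 12d.$$
Since $\omega(n)! \leq n$, we have $\omega(n) = o(\log n)$. Hence if $c_1$ is large enough in terms of $d$, the assumption $\log n \geq c_1\gamma$ implies
\begin{equation} \label{eq: ManyCycles}
\frac{b}{d} > \max\left\{5,\ d\gamma,\ J(2d),\ \frac{\log n}{c_1}\right\}.
\end{equation}

Choose a $\Gamma$-invariant partition of $\Gamma C$ into $m \geq 2$ blocks with $m$ minimal. Then $\Gamma$ acts primitively on the blocks. Some inertia element $\sigma$ acts non-trivially on them, and it moves all $b/m$ cycles in each block that it moves. By Proposition \ref{SmallSupport}, $\sigma$ moves at most $2d$ blocks and $2b/m \leq 2d$. So $m \geq b/d$. By \eqref{eq: ManyCycles} and Jordan's theorem, $\Gamma$ induces either $\Alt_m$ or the full symmetric group on the blocks.

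It remains to return to $K$. The group $\Gamma' = \Gamma \cap \Gal(\ovl{K}/M)$ is normal in $\Gamma$, of index at most $(d\gamma)! < m!/2$. Its image in the symmetric group on the blocks therefore still contains $\Alt_m$. In particular, $\Gamma' C$ meets every block.

Let $G$ be the Galois group of $x$ over $K$, and $G'$ the image of $\Gamma'$ in $G$. As $\varphi$ is defined over $M$, an element of $\Gamma'$ with trivial image in $G$ fixes every cycle in $\Gamma' C$, and hence every block. So the action on the blocks factors through $G'$, and $\Alt_m$ is a composition factor of $G'$. Finally, we have
$$\Gamma' \lhd \Gal(\ovl{K}/M) \lhd \Gal(\ovl{K}/K).$$
Thus $G'$ is subnormal in $G$, and $\Alt_m$ is a composition factor of $G$.
\end{proof}

For Theorem \ref{IntroAbelian} we need an elementary fact about permutation groups.

\begin{proposition} \label{LargeSupport}
Let a finite group $G$ act transitively on a set $O$, and suppose that $G$ has an abelian normal subgroup $A$ of index at most $I$. Then any $\sigma \in G$ that moves a point of $O$ moves at least $|O|/(2I)$ points.
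\end{proposition}

\begin{proof}
Let $O'$ be the $A$-orbit of a point moved by $\sigma$, so that $|O'| \geq |O|/I$. We may assume that $\sigma$ fixes some $y \in O'$. For $a \in A$, it fixes $ay$ exactly when $a^{-1}\sigma a \sigma^{-1}$ fixes $y$. Since $A$ is abelian and normal, these elements $a$ form a subgroup of $A$. This subgroup is proper and contains the stabilizer of $y$ in $A$. So $\sigma$ fixes at most half of $O'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{IntroAbelian}]
Let $x \in K^{\ab}$ be preperiodic, with eventual period $n$, and let $k$ be minimal such that $f^k(x)$ is periodic. Theorem \ref{IntroPeriodic} gives $n < e^{c_1\gamma}$. It suffices to bound $k$ in terms of $d$ and $\gamma$, and we may assume $k \geq 1$.

Replace $f$ and $x$ by $f_0$ and $\varphi(x)$, and let $G = \Gal(L/K_0)$ be the Galois group of $x$ over $K_0$. We have $x \in M^{\ab}$, and $M^{\ab}/K_0$ is Galois. So $G$ has an abelian normal subgroup of index at most $I = (d\gamma)!$.

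For $1 \leq j \leq k$, let $O_j$ be the $G$-orbit of $f^{k-j}(x)$. The map $f^{k-j}: O_k \to O_j$ is surjective with fibers of equal size, and $|O_j|$ is non-decreasing in $j$. Put $s = (d-1)2^{d-1}$. Let $j_0$ be the largest $j$ such that $j = 1$ or $|O_j| \leq 2Is$. Let $E$ be the union of $O_{j_0}$, $O_1$ and the cycles into which $O_1$ is mapped. Then $E$ is $G$-stable and
$$|E| \leq d^{n+1} + 2Is.$$
Let $S_1$ be the set of good places of $K_0$ at which $\prod (y - y') \in K_0^{\times}$ vanishes, the product being over ordered pairs of distinct points of $E$. Proposition \ref{ZeroCount} gives $|S_1| \leq |E|^2h$. Fix a good place $w$ of $L$ not above $S_1$. The points of $E$ have distinct reductions at $w$, so $I_w$ fixes $E$ pointwise. We will show that it fixes $O_k$ pointwise.

We first claim that at most $s$ points of $\bigcup_j O_j$ reduce to critical points of $\ovl{f}$. The reduction of a point $y \in O_1$ is not periodic, since otherwise $y$ would be congruent to a point in the cycle of $f(y)$. So if $z \in O_j$ reduces to $c$, then $j$ is the least integer for which $\ovl{f}^{\,j}(c)$ is periodic. Thus $c$ determines $j$, and it also determines $f^{j-1}(z) \in O_1$. The number of such $z$ is then at most the local degree of $\ovl{f}^{\,j-1}$ at $c$. This degree is at most $2^{d-1}$, because $c, \ovl{f}(c), \ldots, \ovl{f}^{\,j-1}(c)$ are distinct and $\ovl{f}$ has $d-1$ finite critical points counted with multiplicity. Summing over the critical points proves the claim.

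Suppose now that $\sigma \in I_w$ moves $y \in O_k$. Let $j$ be minimal such that $\sigma$ moves $z = f^{k-j}(y) \in O_j$. Then $j > j_0$, so $|O_j| > 2Is$. The points $z$ and $\sigma z$ are distinct, have the same reduction, and have the same image under $f$. Hence $z$ reduces to a critical point. There are at most $s$ such points $z$, and fewer than $|O_k|/(2Is)$ points of $O_k$ lie above each of them. So $\sigma$ moves fewer than $|O_k|/(2I)$ points, contradicting Proposition \ref{LargeSupport}.

We conclude that $\rho(x) \leq |S_1| \leq |E|^2h$. Theorem \ref{IntroRamification} now gives
$$\log_d(k+n) \leq 12\left(|E|^2 + d^2\gamma + d\right),$$
and the right side is bounded in terms of $d$ and $\gamma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{IntroCycles}]
A point of a $K$-rational cycle has cyclic Galois group, so (1) follows from Theorem \ref{IntroPeriodic}.

For (2), let $Y$ be the quotient by $\bb{Z}/n$ of the curve of pairs $(t,z)$ such that $z$ has period $n$ under $f_t$. Every geometric component of $Y$ dominates the parameter curve, and the family has a rational $n$-cycle over its function field. By (1), each component has gonality greater than $2\delta$. A theorem of Frey \cite{Fre94} states that a curve over a number field with infinitely many points of degree at most $\delta$ has gonality at most $2\delta$. We apply it to each component over its field of definition.
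\end{proof}

\end{document}
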